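\documentclass[12pt]{iopart}
\usepackage{iopams,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bin}[2]{{#1 \choose #2}}
\newcommand{\cro}{\mbox{\rm cr}}
\renewcommand{\paragraph}{\refstepcounter{paragraph}
\medskip\noindent {\bf (\theparagraph)}\indent}
\renewcommand{\theparagraph}{\arabic{section}.\arabic{paragraph}}

\newtheorem{theo}{Theorem}
\newtheorem{pr}{Proposition}

\begin{document}

\title[Bubbles and Books]{Bubbles and Books:\\
Proof of the Bla\v{z}ek-Koman Conjecture on Book Crossing Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the $k$-page book crossing number of the complete graph
$K_n$ for all $k$ and $n$, proving a conjecture which goes back to
Bla\v{z}ek and Koman (1964). We treat a book drawing as a many-colour
diagram of the kind underlying the bubble algebra of Grimm and Martin,
and derive an exact identity for the crossings within one colour. Summed
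over the colours, it expresses the number of crossings of any drawing as
the conjectured minimum plus non-negative local terms.

The identity also characterises the optimal drawings, and gives a
crossing lemma for arbitrary graphs in books whose constant is best
possible as the number of pages grows.
\end{abstract}


\section{Introduction}
\setcounter{paragraph}{0}

In 1964 Bla\v{z}ek and Koman \cite{BK64} considered drawings of the
complete graph $K_n$ with the vertices on a line, and each edge in one of
$k$ half planes bounded by that line. These are now called $k$-page book
drawings. The least number of crossings in such a drawing of a graph
$\Gamma$ is its {\em $k$-page crossing number}\/ $\nu_k(\Gamma)$.
Bla\v{z}ek and Koman gave a construction for two pages and indicated its
extension to more. The extension was developed by Damiani, D'Antona and
Salemi \cite{DDS94}, by Shahrokhi, S\'ykora, Sz\'ekely and Vr\v{t}o
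\cite{SSSV96}, and by de Klerk, Pasechnik and Salazar \cite{KPS13}, who
counted its crossings exactly. The count may be written
\begin{equation}\label{Z}
Z_k(n)=\frac{1}{2}\sum_{1\leq \delta<n/k}
(\delta-1)(n-\delta-1)(n-k\delta).
\end{equation}
The conjecture, implicit in \cite{BK64} and explicit in \cite{KPS13}, is
that $\nu_k(K_n)=Z_k(n)$ for all $k$ and $n$.

For $k=1$ there is nothing to prove, and for $n\leq 2k$ both sides vanish
\cite{BeK79}. The case $k=2$ was settled by \'Abrego, Aichholzer,
Fern\'andez-Merchant, Ramos and Salazar \cite{AAFRS13}. Their argument
uses the fact that two pages make up a plane. For $k\geq 3$, finitely
many cases were verified by computer in \cite{KPS13}, and \'Abrego {\em
et al}\/ \cite{AFLS16} proved the conjecture in the range $2k<n\leq 3k$.
For large $n$, the lower bounds of \cite{SSSV96,KPS13,AFLS16} fall short
of $Z_k(n)$ by a constant factor. To our knowledge, not even the leading
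term of $\nu_k(K_n)$ has been determined for any fixed $k\geq 3$.

The same geometry arises in Statistical Mechanics. Grimm and Martin
\cite{GM03} realised the multi-colour Temperley-Lieb algebras by drawing
lines on independent sheets, one for each colour, welded together along a
common frame. Lines of different colours then pass each other freely.
They build half diagrams by moving along the frame and recording the
propagating lines of each colour, and they reduce questions about several
colours to questions about one. A book drawing is a diagram of this kind
in which lines of the same colour may cross, at a price.

In this paper we prove the conjecture. We count
the crossings on one sheet in terms of its propagating lines. We then
find a weight for each line, depending only on the positions of its ends
on the frame, such that the crossings on a sheet are at least the total
weight of its lines, less a constant. Since the frame is shared, the
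weights on all the sheets add up to a number which does not depend on the
colouring. The resulting bound is exactly $Z_k(n)$. We take from
\cite{GM03} the language of sheets and propagating lines; the multiplication
in the algebra is not needed.

Three other precedents should be noted. Firstly, the addition of
one-page inequalities which are linear in the number of edges is the
strategy of \cite{SSSV96,AFLS16}. There all diagonals of the polygon have
the same weight. Secondly, the numbers $\alpha$ and $\beta$ defined below
appear, for an edge of the given colour, in the two-page proof
\cite{AAFRS13}. Thirdly, ranking the entries in each row and column of a
$0$--$1$ matrix is a standard device in extremal theory (cf.\
\cite{FH92}). The new step is to rank the {\em absent}\/ lines as well,
in a way which takes account of their length. This is what makes the
bound exact.

The next section fixes our conventions.


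\section{Diagrams on several sheets}
\setcounter{paragraph}{0}

We describe one sheet first, and then weld several together.

\paragraph{}
Fix $n\geq 2$, and mark points $1,2,\ldots,n$ in order along the frame.
By a {\em pair}\/ we always mean $(b,c)$ with $1\leq b<c\leq n$. Its {\em
length}\/ is $\ell=c-b$. A {\em one-colour diagram}\/ is a set $G$ of
pairs, called its {\em lines}. Unlike in the Temperley-Lieb case, several
lines may share an endpoint, and lines may cross.

A {\em crossing}\/ of $G$ is a quadruple $a<b<c<d$ with $(a,c)\in G$ and
$(b,d)\in G$. Write $\cro(G)$ for the number of crossings. If we close
the frame into a circle, then the lines become chords and the crossings
are the crossings of these chords.

\paragraph{}
A {\em $k$-colour diagram}\/ is a list $G_1,\ldots,G_k$ of disjoint
one-colour diagrams on the same frame. Its number of crossings is
\[
\cro(G_1)+\cdots+\cro(G_k).
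\]
It is a {\em drawing}\/ of a simple graph $\Gamma$ if, for some numbering
of the vertices, $G_1\cup\cdots\cup G_k$ is the edge set of $\Gamma$.

Two edges in the same half plane whose ends interleave must cross.
Conversely, if edges are drawn as semicircles, then these two cross once
and no other crossings occur. Thus $\nu_k(\Gamma)$ is the least number of
crossings of a $k$-colour diagram which is a drawing of $\Gamma$. A
drawing of $K_n$ is simply a colouring of all the pairs.

\paragraph{}
In \cite[\S4.1]{GM03} a half diagram grows from left to right by two
moves: a propagating line of some colour is added, or the last
propagating line of some colour is turned back to the frame. (These are
also the moves of stacks in parallel, cf.\ \cite{AB15}.) Our diagrams
grow in the same way, except that the line turned back need not be the
last one. It then crosses those lines of its own colour which started
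after it and are still propagating.

Accordingly, for a one-colour diagram $G$ and for {\em every}\/ pair
$(b,c)$, whether or not it is a line of $G$, put
\begin{eqnarray*}
\alpha(b,c) &=& \#\{\,a<b \;:\; (a,c)\in G\,\},\\
\beta(b,c) &=& \#\{\,d>c \;:\; (b,d)\in G\,\}.
\end{eqnarray*}
Thus $\alpha$ counts the lines turned back at $c$ which were already
propagating before $b$, and $\beta$ counts the lines added at $b$ which
are still propagating after $c$. The crossings with middle points $b,c$
are obtained by choosing one line of each kind. Hence
\begin{equation}\label{pairing}
\cro(G)=\sum_{b<c}\alpha(b,c)\,\beta(b,c).
\end{equation}

We write $i=b-1$ and $j=n-c$ for the numbers of points to the left and to
the right of the pair. Then
\begin{equation}\label{ij}
0\leq\alpha\leq i,\qquad 0\leq\beta\leq j,\qquad i+j=n-1-\ell .
\end{equation}


\section{Drawings with few crossings}\label{Supper}
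\setcounter{paragraph}{0}

Before turning to lower bounds we recall the construction of
\cite{BK64,DDS94,KPS13}, and give a short count of its crossings.

\subsection{Slopes}

\paragraph{}
Identify the points with $\Z/n\Z$. The {\em slope}\/ of $e=(b,c)$ is
$s(e)=b+c \bmod n$.

Let $(e,f)$ be an ordered couple of crossing chords, and choose one end
$a$ of $e$. Going round the circle from $a$, we meet the ends of $f$ and
$e$ alternately, at gaps $g_1,g_2,g_3,g_4\geq 1$ with sum $n$. Then
\[
e=\{a,\;a+g_1+g_2\},\qquad f=\{a+g_1,\;a+g_1+g_2+g_3\},
\]
so that $s(f)-s(e)=g_1+g_3$. In particular, chords of equal slope never
cross. Every choice of $a$ and of the gaps arises in this way, and each
couple $(e,f)$ arises twice. Thus, for $1\leq\delta\leq n-1$, the number
of ordered crossing couples with $s(f)-s(e)\equiv\delta$ is $nA_\delta$,
where
\[
A_\delta=\frac{1}{2}(\delta-1)(n-\delta-1).
\]

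\subsection{The band construction}

\paragraph{}\label{bands}
Put $r=\lfloor (n-1)/k\rfloor$, so that $n=kr+u$ with $1\leq u\leq k$,
and
\begin{equation}\label{Z2}
Z_k(n)=\sum_{\delta=1}^{r}(n-k\delta)A_\delta .
\end{equation}
Cut the list $0,1,\ldots,n-1$ into $k$ consecutive blocks, $u$ of size
$r+1$ and the rest of size $r$. For $t\in\Z/n\Z$, colour each pair $e$
according to the block containing $s(e)+t$. We call these colourings the
{\em band drawings}\/ of $K_n$.

Two crossing lines of the same colour can be ordered as $(e,f)$, in
exactly one way, so that $s(e)+t$ precedes $s(f)+t$ in their block. Their
distance $\delta$ in the block lies between $1$ and $r$. Conversely, an
ordered crossing couple with $s(f)-s(e)\equiv\delta$, where
$1\leq\delta\leq r$, occurs in this way for exactly
\[
u(r+1-\delta)+(k-u)(r-\delta)=n-k\delta
\]
values of $t$. The $n$ band drawings therefore have $nZ_k(n)$ crossings
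between them. Thus
\begin{pr}\label{upper}
Some band drawing of $K_n$ has at most $Z_k(n)$ crossings.
\end{pr}

In \cite{KPS13} the count is written as a sum over the blocks, in which a
block of size $\rho$ contributes $\rho(\rho-1)(\rho-2)(2n-3-\rho)/24$.
This quantity equals $\sum_{1\leq\delta<\rho}(\rho-\delta)A_\delta$,
since both vanish for $\rho\leq 2$ and have second difference $A_\rho$.
The two forms of $Z_k(n)$ therefore agree.


\section{Combinatorics of one colour}\label{Sone}
\setcounter{paragraph}{0}

Throughout this section $G$ is an arbitrary one-colour diagram, and $r$
is {\em any}\/ integer with $0\leq r\leq n-1$.

\subsection{Triangular numbers}

\paragraph{}
For $z\in\Z$, let $T(z)$ be the number of points $(p,q)$ with positive
integer coordinates and $p+q\leq z$. Thus $T(z)=z(z-1)/2$ for $z\geq 1$,
and $T(z)=0$ for $z\leq 1$.

Let $0\leq p_0\leq p_1$ and $0\leq q_0\leq q_1$ be integers. By inclusion
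and exclusion, the number of integer points with $p_0<p\leq p_1$,
$q_0<q\leq q_1$ and $p+q\leq z$ is
\begin{equation}\label{box}
\fl
T(z-p_0-q_0)-T(z-p_1-q_0)-T(z-p_0-q_1)+T(z-p_1-q_1).
\end{equation}

\paragraph{}
Put
\[
B=\bin{r+1}{3},\qquad C=\bin{r+2}{4}.
\]
Since $r\leq n-1$, we have $T(r-h)=0$ for $h>n-2$. The usual summation of
binomial coefficients gives
\[
\sum_{h=0}^{n-2}T(r-h)=B,\qquad \sum_{h=0}^{n-2}(h+1)\,T(r-h)=C .
\]
Let $\Omega$ be the set of integer points $(x,y)$ with $x,y\geq 0$ and
$x+y\leq n-2$. It has $n-1-h$ points with $x=h$, and $h+1$ points with
$x+y=h$. Hence
\begin{equation}\label{sums}
\sum_{(x,y)\in\Omega}T(r-x)=nB-C,\qquad
\sum_{(x,y)\in\Omega}T(r-x-y)=C .
\end{equation}

\paragraph{}
Define the {\em weight}\/ of a pair of length $\ell$ to be
\begin{equation}\label{weight}
w(\ell)=T(r)-T(r+1-\ell)-T(r+1-(n-\ell)).
\end{equation}
It does not depend on $G$.

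The map $(b,c)\mapsto(\ell-1,j)$ is a bijection from the set of pairs to
$\Omega$, and $r+1-(n-\ell)=r-i-j$, where $(b,c)\mapsto(i,j)$ is another
such bijection. So \eref{sums} gives
\begin{equation}\label{short}
\sum_{b<c}T(r+1-\ell)=nB-C,\qquad \sum_{b<c}T(r+1-(n-\ell))=C .
\end{equation}
Thus $w\leq T(r)$ for every pair, and
\begin{equation}\label{total}
\sum_{b<c}\bigl(T(r)-w(\ell)\bigr)=nB .
\end{equation}

\subsection{Levels}

\paragraph{}
Define the {\em shift}\/ of a pair by
\[
\sigma(b,c)=\left\{
\begin{array}{ll}
0 & \mbox{if } (b,c)\in G,\\
c-b-1 & \mbox{if } (b,c)\notin G,
\end{array}\right.
\]
and its two {\em levels}\/ by
\[
\lambda=\alpha+\sigma,\qquad \mu=\beta+\sigma .
\]
For example, suppose that the lines ending at $c=6$ are $(1,6)$ and
$(4,6)$. Then we have
\[
\begin{array}{c|ccccc}
b & 1 & 2 & 3 & 4 & 5\\ \hline
\alpha & 0 & 1 & 1 & 1 & 2\\
\sigma & 0 & 3 & 2 & 0 & 0\\
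\lambda & 0 & 4 & 3 & 1 & 2
\end{array}
\]
The last row is a permutation of $0,\ldots,4$. This is a general fact.

\begin{pr}\label{levels}
For fixed $c$, the level $\lambda(b,c)$ takes each of the values
$0,1,\ldots,c-2$ exactly once. For fixed $b$, the level $\mu(b,c)$ takes
each of the values $0,1,\ldots,n-b-1$ exactly once.
\end{pr}

\noindent{\em Proof:} Fix $c$. Call $b<c$ {\em occupied}\/ if
$(b,c)\in G$, and {\em vacant}\/ otherwise. Let $h$ be the number of
occupied points.

If $b$ is occupied, then $\lambda(b,c)$ is the number of occupied points
to its left. The occupied points, read from left to right, thus have
levels $0,\ldots,h-1$.

If $b$ is vacant, then $\lambda(b,c)$ counts the occupied points to its
left together with {\em all}\/ the points strictly between $b$ and $c$.
This is $h$ plus the number of vacant points strictly between $b$ and
$c$. The vacant points, read from right to left, thus have levels
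$h,\ldots,c-2$.

The statement for $\mu$ follows by reflecting the frame. \hfill$\square$

\paragraph{}
Fixing $c$ is the same as fixing $j$, and $c-2=n-2-j$. So
proposition~\ref{levels} says that $(b,c)\mapsto(\lambda,j)$ is a
bijection from the set of pairs to $\Omega$. Likewise
$(b,c)\mapsto(\mu,i)$ is a bijection to $\Omega$. By \eref{sums} we have,
{\em whatever the diagram $G$},
\begin{eqnarray}
\sum_{b<c}\bigl[T(r-\lambda)-T(r-\lambda-j)\bigr] &=& nB-2C,
\label{col}\\
\sum_{b<c}\bigl[T(r-\mu)-T(r-\mu-i)\bigr] &=& nB-2C .
\label{row}
\end{eqnarray}

\subsection{The crossing identity}

\paragraph{}
Fix a pair $(b,c)$ and write $R=r-\sigma$. Consider the following two
numbers of integer points $(p,q)$:
\begin{eqnarray*}
D^{+} &=& \#\{\,0<p\leq\alpha,\;\; 0<q\leq\beta,\;\; p+q>R\,\},\\
D^{-} &=& \#\{\,\alpha<p\leq i,\;\; \beta<q\leq j,\;\; p+q\leq R\,\}.
\end{eqnarray*}
We call $D_G(b,c)=D^{+}+D^{-}$ the {\em defect}\/ of $G$ at the pair. It
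is a non-negative integer.

By \eref{ij} we may apply \eref{box} to both rectangles. This gives
\begin{eqnarray*}
\fl
\alpha\beta-D^{+} &=& T(R)-T(R-\alpha)-T(R-\beta)+T(R-\alpha-\beta),\\
\fl
D^{-} &=& T(R-\alpha-\beta)-T(R-i-\beta)-T(R-\alpha-j)+T(R-i-j).
\end{eqnarray*}
Subtract the second equation from the first. The term $T(R-\alpha-\beta)$
cancels. Since $R-\alpha=r-\lambda$ and $R-\beta=r-\mu$, we are left with
\begin{eqnarray}
\alpha\beta-D_G &=& \bigl[T(R)-T(R-i-j)\bigr]\nonumber\\
&& -\bigl[T(r-\lambda)-T(r-\lambda-j)\bigr]\nonumber\\
&& -\bigl[T(r-\mu)-T(r-\mu-i)\bigr].\label{local}
\end{eqnarray}

\paragraph{}
It remains to evaluate the first bracket. If $(b,c)\in G$, then $R=r$ and
$R-i-j=r+1-(n-\ell)$. If $(b,c)\notin G$, then $R=r+1-\ell$ and
$R-i-j=r+2-n\leq 1$, so that $T(R-i-j)=0$. By \eref{weight}, therefore,
\[
T(R)-T(R-i-j)=\left\{
\begin{array}{ll}
T(r+1-\ell)+w(\ell) & \mbox{if } (b,c)\in G,\\
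T(r+1-\ell) & \mbox{if } (b,c)\notin G.
\end{array}\right.
\]

Now sum \eref{local} over all pairs. By \eref{pairing} the left hand side
gives $\cro(G)-\sum D_G$. By \eref{short} the first bracket gives $nB-C$
plus the total weight of the lines of $G$. By \eref{col} and \eref{row}
each of the other two brackets gives $nB-2C$. We have proved
\begin{theo}\label{one}
For every one-colour diagram $G$ on $n$ points, and every integer $r$
with $0\leq r\leq n-1$,
\begin{equation}\label{identity}
\fl
\cro(G)=\sum_{(b,c)\in G}w(c-b)\;-\;n\bin{r+1}{3}+3\bin{r+2}{4}
\;+\;\sum_{b<c}D_G(b,c).
\end{equation}
In particular, omitting the last sum gives a lower bound for $\cro(G)$.
\end{theo}

\paragraph{}
Examples: For $r=2$ the sides of the $n$-gon have weight $0$ and its
diagonals have weight $1$. We recover the familiar fact that $m$
diagonals have at least $m-(n-3)$ crossings.

For $n=5$ and $r=3$, take $G=\{(1,3),(2,4)\}$. Each line has weight $2$.
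There is a defect $1$ at each of the pairs $(2,4)$ and $(3,4)$, and none
elsewhere. Equation \eref{identity} reads $1=4-20+15+2$.


\section{Many colours, optimal drawings and general graphs}
\setcounter{paragraph}{0}

We now weld the sheets together.

\subsection{The complete graph}

\paragraph{}
Let $G_1,\ldots,G_k$ be any drawing of $K_n$, and take
$r=\lfloor(n-1)/k\rfloor$. Add the identities \eref{identity} for the $k$
colours. Every pair is a line of exactly one colour, so by \eref{total}
the weights add up to $\bin{n}{2}T(r)-nB$. Thus
\begin{equation}\label{welded}
\fl
\sum_{\kappa=1}^{k}\cro(G_\kappa)=\bin{n}{2}T(r)-(k+1)nB+3kC
+\sum_{\kappa=1}^{k}\sum_{b<c}D_{G_\kappa}(b,c).
\end{equation}

To identify the constant, note that
\[
\fl
\sum_{\delta=1}^{r}(\delta-1)=T(r),\qquad
\sum_{\delta=1}^{r}\frac{\delta(\delta-1)}{2}=B,\qquad
\sum_{\delta=1}^{r}\frac{(\delta+1)\delta(\delta-1)}{2}=3C .
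\]
It follows that
\[
\sum_{\delta=1}^{r}A_\delta=\frac{n-1}{2}\,T(r)-B,\qquad
\sum_{\delta=1}^{r}\delta A_\delta=nB-3C ,
\]
and hence, by \eref{Z2}, that
\begin{equation}\label{Z3}
Z_k(n)=\bin{n}{2}T(r)-(k+1)nB+3kC .
\end{equation}
So the number of crossings of any drawing is $Z_k(n)$ plus the sum of its
defects, and is at least $Z_k(n)$. Together with proposition~\ref{upper}
this proves the conjecture:
\begin{theo}\label{main}
For all $k\geq 1$ and $n\geq 2$, with $r=\lfloor(n-1)/k\rfloor$,
\[
\fl
\nu_k(K_n)=Z_k(n)=
\bin{n}{2}\bin{r}{2}-(k+1)\,n\bin{r+1}{3}+3k\bin{r+2}{4}.
\]
\end{theo}

For example, $\nu_3(K_n)=2,5,9,20,34,51,83$ for $n=7,\ldots,13$. For
fixed $k$ and $n\to\infty$ we have $r\sim n/k$, and so
\begin{equation}\label{asym}
\nu_k(K_n)\sim\frac{2k-1}{24k^3}\,n^4 .
\end{equation}

\paragraph{}
The proof also tells us which drawings are optimal, namely those with no
defects. Now $D^{+}$ vanishes exactly when its rectangle is empty or
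$\alpha+\beta\leq R$. Similarly $D^{-}$ vanishes exactly when its
rectangle is empty or $\alpha+\beta+2>R$. That is,
\begin{pr}\label{optimal}
Let $r=\lfloor(n-1)/k\rfloor$. A $k$-colour drawing of $K_n$ has the
least possible number of crossings if and only if the following hold for
every colour and every pair $(b,c)$:
\begin{enumerate}
\item if $\alpha>0$ and $\beta>0$, then $\alpha+\beta+\sigma\leq r$;
\item if $\alpha<b-1$ and $\beta<n-c$, then
$\alpha+\beta+\sigma\geq r-1$.
\end{enumerate}
\end{pr}

\subsection{On graphs which are not complete}

\paragraph{}
Let $\Gamma$ be a simple graph with $n$ vertices and $m$ edges, and take
any drawing of it. The terms of \eref{total} are non-negative, so the
edges of $\Gamma$ have total weight at least $mT(r)-nB$, however the
vertices are numbered. Adding \eref{identity} over the colours as before,
we obtain, for every $r$ with $0\leq r\leq n-1$,
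\begin{equation}\label{general}
\nu_k(\Gamma)\geq m\bin{r}{2}-(k+1)\,n\bin{r+1}{3}+3k\bin{r+2}{4}.
\end{equation}

Suppose that $m\geq(k+1)n$, and put $x=2m/((k+1)n)$. Then
$2\leq x\leq n-1$, so we may take $r=\lfloor x\rfloor$. On discarding the
last term of \eref{general} we find
\[
\nu_k(\Gamma)\geq\frac{(k+1)n}{12}\,r(r-1)(3x-2r-2).
\]
Each of the factors $r$, $r-1$ and $3x-2r-2$ is at least $x-2\geq 0$.
Thus
\begin{theo}\label{lemma}
A simple graph $\Gamma$ with $n$ vertices and $m\geq(k+1)n$ edges
satisfies
\[
\nu_k(\Gamma)\geq\frac{2}{3}\,
\frac{\bigl(m-(k+1)n\bigr)^3}{(k+1)^2\,n^2}.
\]
\end{theo}

A bound of order $m^3/(k^2n^2)$, with a much smaller constant, goes back
to \cite{SSSV96}. For $K_n$ our bound is asymptotic to
$n^4/(12(k+1)^2)$, and the ratio of this to \eref{asym} tends to $1$ as
$k$ grows. Hence no constant larger than $2/3$ is valid for all $k$.

\paragraph{}
Complete graphs are not the only ones for which \eref{general} is exact.
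\begin{pr}\label{matching}
Let $r=\lfloor(n-1)/k\rfloor\geq 1$, and let $M$ be a matching in $K_n$
with at most $n/2-r$ edges. Then
\[
\nu_k(K_n-M)=Z_k(n)-|M|\bin{r}{2}.
\]
\end{pr}

\noindent{\em Proof:} The lower bound is \eref{general} combined with
\eref{Z3}.

For the upper bound, take a band drawing with $Z_k(n)$ crossings. By
(\ref{bands}), some colour consists of the chords of $r+1$ consecutive
slopes $s,\ldots,s+r$. Call a chord {\em long}\/ if its length lies
between $r$ and $n-r$. There are at least $n-2r$ points $a$ for which the
residue of $s-2a$ modulo $n$ lies in this range. So at least $n/2-r$
chords of slope $s$ are long. They form a matching, and no two of them
cross.

A long chord $\{a,c\}$ of slope $s$ is crossed by each of the $T(r)$
distinct chords $\{a+p,c+q\}$ with $p,q\geq 1$ and $p+q\leq r$, and these
all have its colour. Deleting $|M|$ long chords of slope $s$ therefore
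removes at least $|M|\,T(r)$ crossings, and leaves a drawing of a graph
isomorphic to $K_n-M$. \hfill$\square$


\section{Conclusions and discussion}
\setcounter{paragraph}{0}

The band drawings are optimal for every number of pages. The proof uses
no property of the union of two sheets, and this is why it is indifferent
to the number of colours. For $k=2$ it gives a new proof of the value of
$\nu_2(K_n)$ found in \cite{AAFRS13}. It says nothing about drawings in
the plane whose edges are allowed to cross the frame.

In the language of Statistical Mechanics, $\nu_k(K_n)$ is the ground
state energy of a $k$-state antiferromagnetic Potts model, with a spin on
each chord of the $n$-gon and a bond at each crossing. For $n>2k$ this
model is frustrated. Equation \eref{welded} rewrites its energy as a
constant plus non-negative terms which can all vanish at once.
Proposition~\ref{optimal} thus describes all the ground states, although
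we have not counted them.

Two natural questions are left open. The first concerns complete
bipartite graphs. Theorem~\ref{lemma} gives
$\nu_k(K_{n,n})\geq(1-o(1))\,n^4/(6(k+1)^2)$ for fixed $k$, while the
construction of \cite{KPS14} has asymptotically $n^4/(4k^2)$ crossings.
The second concerns the best constant in theorem~\ref{lemma} for fixed
$k$. With one page the theorem gives about $m^3/(6n^2)$ crossings, and we
do not claim that this is sharp. In both problems the defects in
\eref{identity} record exactly what is lost on each sheet, and they would
be the natural place to look for an improvement.


\end{document}
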